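\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\aff}{Aff}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\js}{\mathcal{Z}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\tr}{\mathcal{T}}
\newcommand{\jj}{\mathcal{J}}
\newcommand{\roe}{\mathcal{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dlip}{d_{\mathrm{Lip}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
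\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\title{Weyl's problem in non-simple $\mathcal{Z}$-stable $\mathrm{C}^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weyl's problem asks for the distance between two unitary orbits in terms of spectral data. We solve it, up to a constant depending only on $n$, for commuting $n$-tuples of self-adjoint elements in an arbitrary unital, separable, exact, $\mathcal{Z}$-stable $\mathrm{C}^*$-algebra $B$. For normal elements, the constant is universal. The algebra need not be simple or nuclear, and nothing is assumed about its real rank, its traces or the two spectra. The distance is computed from three invariants: the $\infty$-Wasserstein distance, an index in the $K$-theory of an ideal of $C_0(\mathbb{R}^n,B)$, and a flux that generalises the de la Harpe--Skandalis determinant. It follows that these invariants decide approximate unitary equivalence of arbitrary unital $^*$-homomorphisms from commutative $\mathrm{C}^*$-algebras into $B$. The proof does not use the classification of embeddings.
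\end{abstract}

\maketitle

\section*{Introduction}

This article is about the distance between unitary orbits in $\cs$-algebras that absorb the Jiang--Su algebra $\js$. We have three aims:
\begin{enumerate}[(I)]
\item \label{goal:a} to compute this distance for normal elements and commuting tuples, with constants that do not depend on their spectra;
\item \label{goal:b} to do so in algebras with arbitrary ideal structure and traces;
\item \label{goal:c} to deduce a description of the spaces of $^*$-homomorphisms from commutative $\cs$-algebras into these algebras.
\end{enumerate}

By a \emph{tuple} in a unital $\cs$-algebra $B$ we mean an $n$-tuple $a=(a_1,\dots,a_n)$ of commuting self-adjoint elements. A normal element is the same thing as a pair. The quantities to be computed are
\begin{align*}
d_U(a,b)&=\inf_{u\in\uu(B)}\ \max_{1\le j\le n}\|a_j-ub_ju^*\|,\\
\dlip(a,b)&=\inf_{u\in\uu(B)}\ \sup\{\|f(a)-uf(b)u^*\| \mid f\colon\rr^n\to\rr\text{ is $1$-Lipschitz}\}.
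\end{align*}
For Hermitian matrices, Weyl's inequality identifies $d_U$ with the optimal matching distance between the eigenvalues, which is the $\infty$-Wasserstein distance $W_\infty$ between the spectral measures. For normal matrices, the two agree up to a universal constant \cite{BDM}, but not exactly \cite{Holbrook}. This is why Aim~\ref{goal:a} allows for a constant. Davidson treated normal operators on Hilbert space \cite{Davidson86} and normal elements of the Calkin algebra \cite{Davidson84}, where the Fredholm index contributes as well.

Most subsequent work concerns \emph{simple} algebras. Estimates for normal elements are due to Skoufranis \cite{Skoufranis} in the purely infinite case and to Hu and Lin \cite{HuLin} in the finite case of real rank zero. Jacelon, Strung and Toms \cite{JST} dealt with self-adjoint elements of connected spectrum in simple $\js$-stable algebras. Optimal transport was combined with classification in \cite{JSV,JacelonMetrics,JacelonLyre} to give exact formulas for embeddings of $C(X)$ and related algebras, for suitable spaces $X$, and in \cite{JacelonHW} to give a $2$-norm analogue. In \cite[Theorem 6.6]{JacelonLyre}, which is our starting point, the codomain is simple and nuclear, and either it has real rank zero or else it is monotracial and the domain has trivial $K_1$. Jacelon points out there that determinants must enter into any treatment of more general codomains, and asks for such a treatment.

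Much less is known about Aim~\ref{goal:b}. There are results for positive elements under stable rank one and related hypotheses \cite{CE,RS,EL}, and for unitary and normal elements in special classes of algebras \cite{Cantier,AEL}. The strategy of \cite{JSV,JacelonLyre} is not available, because it obtains its conjugating unitaries from classification theorems such as \cite[Theorem B]{CGSTW}, whose codomains are simple. The ideal-related classification of Kirchberg and Gabe (see \cite{Gabe}) has no such restriction, but it does not allow for traces.

Our invariants depend on a scale $r>0$. They are defined in Section~\ref{section:invariants}, and can be summarised as follows.
\begin{itemize}
\item The distance $W_\infty(a,b)$ compares the spectral measures of $a$ and $b$ with respect to all lower semicontinuous traces on $B$.
\item The \emph{index} $\ind_r(a,b)$ is obtained by evaluating a Bott element on $(a-\lambda)/r$ and on $(b-\lambda)/r$, for $\lambda\in\rr^n$. It lies in $K_1(J_r)$, where $J_r$ is the ideal of $C_0(\rr^n,B)$ whose fibre at $\lambda$ is generated by the parts of $a$ and $b$ within distance $r$ of $\lambda$.
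\item If the index vanishes, then a homotopy that witnesses this has a Chern--Simons form with respect to each trace. The \emph{flux} $\Delta_r(a,b)$ is the least possible size of these forms, modulo exact forms, relative to the local spectral mass.
\end{itemize}
We combine them into the \emph{spectral transport distance}
\begin{equation} \label{eqn:delta}
\delta(a,b)=\inf\{r>W_\infty(a,b) \mid \ind_r(a,b)=0 \text{ and } \Delta_r(a,b)\le1\}.
\end{equation}
The operator norm plays no quantitative role in this definition. In particular, no bound is imposed on the length, the modulus of continuity or the matrix size of the homotopies.

\begin{thm} \label{thm:a}
For every $n\in\nn$, there is a constant $C_n$ such that
\[
C_n^{-1}\delta(a,b)\le d_U(a,b)\le\dlip(a,b)\le C_n\delta(a,b)
\]
for every unital, separable, exact, $\js$-stable $\cs$-algebra $B$ and all commuting self-adjoint $n$-tuples $a$ and $b$ in $B$.
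\end{thm}

Aim~\ref{goal:c} is met by the following consequence. Its second part concerns the unitary distance of \cite[Definition 6.5]{JacelonLyre}. It applies to compact Riemannian manifolds and to the fractals and simplicial spheres considered in that article.

\begin{thm} \label{thm:b}
Let $B$ be as in Theorem~\ref{thm:a}, let $X\subseteq\rr^n$ be compact, and let $\varphi,\psi\colon C(X)\to B$ be unital $^*$-homomorphisms. Write $a$ and $b$ for the images of the coordinate functions.
\begin{enumerate}[(1)]
\item The maps $\varphi$ and $\psi$ are approximately unitarily equivalent if and only if $\tau\circ\varphi=\tau\circ\psi$ for every lower semicontinuous trace $\tau$ on $B$, and $\ind_r(a,b)=0$ and $\Delta_r(a,b)=0$ for every $r>0$.
\item If $\rho$ is a metric on $X$ that is Lipschitz equivalent to the Euclidean one, then the unitary distance between $\varphi$ and $\psi$ relative to the canonical nucleus of $(C(X),\rho)$ is Lipschitz equivalent to $\delta(a,b)$. The constants depend only on $n$ and on the distortion of $\rho$.
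\end{enumerate}
\end{thm}

There are two opposite situations in which the flux can be eliminated. Below, $d_H$ is the Hausdorff distance, $\spec$ is the joint spectrum, and $\asymp$ means equivalence up to constants that depend only on $n$.

\begin{thm} \label{thm:c}
Let $B$, $a$ and $b$ be as in Theorem~\ref{thm:a}.
\begin{enumerate}[(1)]
\item Suppose that $B$ is $\mathcal{O}_\infty$-stable, and let $h$ be the supremum of $d_H(\spec(a+I),\spec(b+I))$ over the proper closed ideals $I$ of $B$. Then,
\[
d_U(a,b)\asymp\inf\{r>h\mid\ind_r(a,b)=0\}.
\]
\item Suppose that there is a convex set $X$ that is the joint spectrum of both $a$ and $b$ in every nonzero quotient of $B$. Then, $d_U(a,b)\asymp W_\infty(a,b)$.
\end{enumerate}
\end{thm}

The constants come from a uniform boundedness argument, and we do not estimate them. So our results do not contain the exact equalities of \cite{JSV,JacelonMetrics,JacelonLyre}, and we do not treat the noncommutative domains that appear in the last two of these.

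The substance of Theorem~\ref{thm:a} is the upper bound. We first use strict comparison to show that a homotopy of bounded flux can be replaced by one that has bounded size and bounded Lipschitz constant, and that lives in the local hereditary subalgebras rather than the local ideals. This new homotopy can be wrapped around a torus. Integration over the torus then shows that two projections have the same $K_0$-class in an algebra of operators having bounded commutators with $a\oplus b$, and Jiang's cancellation theorem \cite{Jiang} supplies the unitary.

Several of the ideas have precedents. The flux is a relative Chern character in the sense of Karoubi \cite{Karoubi}. Its lowest component is the determinant of \cite{dlHS}, which is developed for unbounded traces in \cite{GM}. The $K$-theory of products is used to make uniqueness theorems uniform in \cite{GongLin,DE}, and Jiang's theorems are used to remove stabilisations in \cite{CGSTW}. The passage to $a\oplus b$ is Connes' $2\times2$ matrix trick. Section~\ref{section:paths} is modelled on the spectral sections of \cite{MP}, and Section~\ref{section:orbits} borrows from controlled $K$-theory \cite{Yu} and from Kirby's torus trick. The lower bound uses the Fourier method of \cite{BDM}.

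\subsection*{Organisation}

Section~\ref{section:invariants} defines the invariants and proves the lower bound (Proposition~\ref{prop:lower}). In Section~\ref{section:paths}, we show that paths of unitaries with bounded determinant can be shortened (Proposition~\ref{prop:products}), and in Section~\ref{section:fillings} we extend this from paths to cubes of any dimension (Proposition~\ref{prop:filling}). Section~\ref{section:orbits} contains the upper bound (Theorem~\ref{thm:upper}) and the proof of Theorem~\ref{thm:a}. Theorems~\ref{thm:b} and~\ref{thm:c} are proved in Section~\ref{section:embeddings}.

\begin{notation}
The following conventions are in force.
\begin{itemize}
\item $O(\lambda,r)$ is the open Euclidean ball in $\rr^n$ with centre $\lambda$ and radius $r$, and $U_r$ is the open $r$-neighbourhood of $U\subseteq\rr^n$.
\item $\tr(A)$ is the set of lower semicontinuous traces $A_+\to[0,\infty]$, and $T(A)$ is the set of tracial states. Traces are extended to matrices without normalisation, and linearly to the ideal $\{x\mid\tau(|x|)<\infty\}$. For positive $x$, $d_\tau(x)=\lim_k\tau(x^{1/k})$, and $\her(x)$ is the hereditary subalgebra generated by $x$.
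\item Cuntz subequivalence is written $\precsim$. We use its basic properties \cite[Section 2]{RordamUHF} freely.
\item $\uu_N(A)$ is the group of unitaries in $1+M_N(A)$, and $\uu_\infty(A)$ is the union of these groups. The \emph{determinant} of a piecewise smooth path $\omega$ in $\uu_N(A)$ with respect to a bounded trace $\tau$ is $\Det_\tau\omega=\frac1{2\pi\ii}\int\tau(\omega^*\dot\omega)\,dt$. On loops, it is the pairing of $\tau$ with $K_0(A)=\pi_1(\uu_\infty(A))$ \cite{dlHS}.
\end{itemize}
\end{notation}

\section{Index and flux} \label{section:invariants}

From now on, $n$ is odd. A tuple of even length is given an extra coordinate equal to zero, which does not affect $d_U$, $\dlip$ or $W_\infty$. In this section, $a$ and $b$ are tuples in an arbitrary unital $\cs$-algebra $B$.

\begin{definition} \label{def:wass}
For $\tau\in\tr(B)$ and an open set $U\subseteq\rr^n$, let $\mu^a_\tau(U)=d_\tau(f(a))$, where $f\ge0$ is any continuous function with $\{f>0\}=U$. The \emph{$\infty$-Wasserstein distance} $W_\infty(a,b)$ is the infimum of those $r>0$ such that
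\[
\mu^a_\tau(U)\le\mu^b_\tau(U_r)\quad\text{and}\quad\mu^b_\tau(U)\le\mu^a_\tau(U_r)
\]
for all $\tau$ and $U$. The \emph{local mass} at $\lambda\in\rr^n$ is
\[
m_\tau(\lambda,r)=\mu^a_\tau(O(\lambda,r))+\mu^b_\tau(O(\lambda,r)).
\]
\end{definition}

For each odd $n$, we fix once and for all a smooth unitary-valued function $g\colon\rr^n\to M_{N_0}$ that represents a generator of $K_1(C_0(\rr^n))\cong\zz$, with $g-1$ supported in $O(0,\frac14)$. Set
\[
u_{a,r}(\lambda)=g\big((a-\lambda)/r\big)\in M_{N_0}(B).
\]
Let $\jj_r$ be the \emph{algebraic} ideal of $C^\infty(\rr^n,B)$ generated by the functions
\begin{equation} \label{eqn:generators}
\lambda\mapsto f(a-\lambda),\quad\lambda\mapsto f(b-\lambda)\qquad(f\in C_c^\infty(O(0,r))).
\end{equation}
It consists of compactly supported functions, it is closed under differentiation, and it contains the entries of $u_{a,r}-1$ and $u_{b,r}-1$. Its closure in $C_0(\rr^n,B)$ is
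\[
J_r=\{F\in C_0(\rr^n,B)\mid F(\lambda)\in I_r(\lambda)\text{ for every }\lambda\},
\]
where $I_r(\lambda)$ is the closed ideal of $B$ generated by $f(a)$ and $f(b)$ for $f\in C_0(O(\lambda,r))$.

\begin{definition} \label{def:index}
The \emph{index} at scale $r$ is
\[
\ind_r(a,b)=[u_{a,r}]-[u_{b,r}]\in K_1(J_r).
\]
An \emph{$r$-homotopy} from $a$ to $b$ is a continuous map $H\colon[0,1]\times\rr^n\to\uu_N(B)$, for some $N$, with $H(0,\cdot)=u_{a,r}\oplus1$ and $H(1,\cdot)=u_{b,r}\oplus1$, which has the following property. On each interval $S$ of some finite partition of $[0,1]$, the entries of $H-1$ belong to the algebraic ideal of $C^\infty(S\times\rr^n,B)$ generated by the functions \eqref{eqn:generators}.
\end{definition}

An $r$-homotopy exists if and only if $\ind_r(a,b)=0$. Indeed, a path in $\uu_N(J_r)$ with the given endpoints can be approximated by a piecewise linear path $z$ of invertibles with vertices in $1+M_N(\jj_r)$. Its polar part $z(z^*z)^{-1/2}$ is an $r$-homotopy, because $(z^*z)^{-1/2}-1$ is the product of $z^*z-1$ and a holomorphic function of $z^*z$.

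For $j=2l+1$, a trace $\tau$ and a smooth unitary-valued function $w$, the $j$th \emph{Chern form} is
\[
\ch^\tau_j(w)=\frac{l!}{j!\,(2\pi\ii)^{l+1}}\,\tau\big((w^*dw)^j\big).
\]
It is real and closed, it is additive under direct sums, and it is unchanged when $w$ is multiplied by a constant unitary. For scalar matrices, its integral over a generator of $\pi_j(\uu_\infty(\mathbb{C}))$ is $\pm1$. Given an $r$-homotopy $H=H(s,\lambda)$ and an even number $k<n$, we define the $k$-form
\[
\Phi^\tau_k(H)=\int_0^1\iota_{\partial/\partial s}\ch^\tau_{k+1}(H)\,ds.
\]
This makes sense at every $\lambda$ with $m_\tau(\lambda,r)<\infty$, since the values at such a point of the functions \eqref{eqn:generators} and of their derivatives are in the domain of $\tau$.

\begin{definition} \label{def:flux}
The \emph{flux} $\Delta_r(a,b)\in[0,\infty]$ is the infimum of those $K>0$ for which there exist an $r$-homotopy $H$ from $a$ to $b$ and forms $\gamma_1,\gamma_3,\dots,\gamma_{n-2}$ on $\rr^n$, of the indicated degrees and with self-adjoint coefficients in $\jj_r$, such that
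\begin{equation} \label{eqn:flux}
\big|\Phi^\tau_k(H)(\lambda)+\tau(d\gamma_{k-1}(\lambda))\big|\le Kr^{-k}m_\tau(\lambda,r)
\end{equation}
for all even $k<n$ and all $\tau\in\tr(B)$ and $\lambda\in\rr^n$ with $m_\tau(\lambda,r)<\infty$. Here, $\gamma_{-1}=0$ and $|\cdot|$ is the Euclidean norm on forms. The distance $\delta(a,b)$ is now defined by \eqref{eqn:delta}.
\end{definition}

Note that $\Delta_r(a,b)<\infty$ entails $\ind_r(a,b)=0$. The powers of $r$ are chosen so that $\Delta_r(a,b)=\Delta_1(a/r,b/r)$. We can therefore always rescale to $r=1$.

\begin{remark} \label{rem:meaning}
The function $\Phi_0^\tau(H)$ is the determinant of the path $H(\cdot,\lambda)$. For bounded $\tau$, Stokes' theorem gives
\begin{equation} \label{eqn:continuity}
d\Phi^\tau_k(H)=\ch^\tau_{k+1}(u_{b,r})-\ch^\tau_{k+1}(u_{a,r}).
\end{equation}
When $k=n-1$, the right-hand side is, up to sign, $\mu^b_\tau-\mu^a_\tau$ mollified at scale $r$. So \eqref{eqn:continuity} is the continuity equation for a flow of spectral mass, and \eqref{eqn:flux} bounds the speed of this flow by a multiple of $r$. Two $r$-homotopies differ by a loop, that is, by an element of $K_0(J_r)$. Once $H$ has been chosen, \eqref{eqn:flux} is a convex condition on the forms $\gamma_{k-1}$ that involves only traces.
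\end{remark}

\begin{example} \label{ex:haar}
If $B$ is simple, then $J_r=C_0(\Omega_r)\otimes B$, where $\Omega=\spec(a)\cup\spec(b)$. Let $a\in\js$ be a unitary whose spectral measure is Haar measure, and let $b=-a$. Then $W_\infty(a,b)=0$, and rotation of the circle shows that $\ind_r(a,b)=0$ for every $r$. But the determinants of $a$ and $b$ in $\rr/\zz$ differ by $\frac12$, so $d_U(a,b)>0$. Thus, the flux cannot be omitted from \eqref{eqn:delta}.
\end{example}

\begin{lemma} \label{lemma:rotation}
Let $w\in B$ be a unitary and let $\xi=\frac\pi2\left(\begin{smallmatrix}0&-w^*\\w&0\end{smallmatrix}\right)$. Then, all of the forms $\Phi_k^\tau$ vanish for the homotopy $\exp(s\xi)(u_{b,r}\oplus1)\exp(-s\xi)$ from $u_{b,r}\oplus1$ to $1\oplus u_{wbw^*,r}$. Consequently, $W_\infty$, $\ind_r$, $\Delta_r$ and $\delta$ depend only on the unitary orbits of $a$ and $b$.
\end{lemma}

\begin{proof}
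Call the homotopy $H$ and write $u=u_{b,r}$. After conjugation by $\exp(-s\xi)$, the form $H^*dH$ becomes
\[
(u^*du\oplus0)+\big((u\oplus1)^*\xi(u\oplus1)-\xi\big)ds.
\]
The first summand is diagonal and the second is off-diagonal. Each term of $\Phi^\tau_k(H)$ involves the second exactly once, so has trace zero. Following $H$ by the reverse of the corresponding homotopy for the tuple $wbw^*$ and the unitary $1$, we obtain an $r$-homotopy from $b$ to $wbw^*$ whose forms vanish. Since $\jj_r$ and $\mu^b_\tau$ are unaffected by conjugating $b$, and the same applies to $a$, the last assertion follows.
\end{proof}

\begin{proposition} \label{prop:lower}
There is a constant $C$, depending only on $n$, such that $W_\infty(a,b)<r$ and $\Delta_r(a,b)\le Cd_U(a,b)/r$ whenever $r>Cd_U(a,b)$.
\end{proposition}

\begin{proof}
By rescaling and Lemma~\ref{lemma:rotation}, it is enough to show that $W_\infty(a,b)<1$ and $\Delta_1(a,b)\le C\eps$ when $\eps=\max_j\|a_j-b_j\|$ is smaller than some constant. Here and below, constants depend only on $n$. We write smooth, compactly supported functions as $F(x)=\int\widehat F(\xi)\exp(\ii\xi\cdot x)\,d\xi$ and use the inequality
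\begin{equation} \label{eqn:duhamel}
\|\exp(\ii\xi\cdot a)-\exp(\ii\xi\cdot b)\|\le\eps\textstyle\sum_j|\xi_j|.
\end{equation}

Fix $\theta\in C_c^\infty(O(0,\frac14))$ with $\theta(0)=1$, and let
\[
w=\int\widehat\theta(\xi)\exp(\ii\xi\cdot a)\exp(-\ii\xi\cdot b)\,d\xi.
\]
By \eqref{eqn:duhamel}, $\|w-1\|<1$ for small $\eps$. For $f_1,f_2\in C_c^\infty(\rr^n)$, we have
\[
f_1(a)wf_2(b)=\iint\widehat F(\xi,\eta)\exp(\ii\xi\cdot a)\exp(\ii\eta\cdot b)\,d\xi\,d\eta,
\]
where $F(x,y)=f_1(x)\theta(x-y)f_2(y)$. This vanishes if the supports of $f_1$ and $f_2$ are at least $\frac14$ apart. Given an open set $U$ and a positive $f\in C_c^\infty(U)$, choose a positive $\chi\in C_c^\infty(U_{1/2})$ that equals $1$ on $(\supp f)_{1/4}$. Then $f(a)=f(a)w\chi(b)w^{-1}$, so $f(a)\precsim\chi(b)$. It follows that $\mu^a_\tau(U)\le\mu^b_\tau(U_{1/2})$, and by symmetry that $W_\infty(a,b)\le\frac12$.

Next, \eqref{eqn:duhamel} gives $\|u_{a,1}-u_{b,1}\|\le C\eps$. For small $\eps$, the function $h=-\ii\log(u_{a,1}^*u_{b,1})$ therefore has entries in $\jj_1$, norm at most $2C\eps$, and first derivatives bounded by a constant. So $H=u_{a,1}\exp(\ii sh)$ is a $1$-homotopy whose first derivatives in $\lambda$ are bounded by a constant, and $H^*\partial_sH=\ii h$. Hence, $|\Phi^\tau_k(H)(\lambda)|$ is at most a constant multiple of $\tau(|h(\lambda)|)$. Finally, at the point $\lambda$,
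\[
\tau(|h|)\le\|h\|\big(d_\tau(|u_{a,1}-1|)+d_\tau(|u_{b,1}-1|)\big)\le2C\eps N_0\,m_\tau(\lambda,1).\qedhere
\]
\end{proof}

\section{Paths of bounded determinant} \label{section:paths}

Exactness and $\js$-stability will be used only through the following three facts.
\begin{enumerate}[(Z1)]
\item Hereditary subalgebras of separable $\js$-stable $\cs$-algebras are $\js$-stable. If $B$ is unital, separable and $\js$-stable, then there are unital $^*$-homomorphisms $\theta_k\colon B\otimes\js\to B$ with $\theta_k(x\otimes1)\to x$ for every $x\in B$ \cite[Corollary 3.1 and Theorem 2.2]{TW}.
\item In a unital $\js$-stable $\cs$-algebra $A$, full projections with the same $K_0$-class are Murray--von Neumann equivalent, and every element of $K_1(A)$ is represented by a unitary in $A$ \cite[Theorems 1 and 2]{Jiang}.
\item Let $A$ be exact and $\js$-stable, and let $x,y\in M_N(A)_+$. If there is $t<1$ such that $d_\tau(x)\le td_\tau(y)$ for every $\tau\in\tr(A)$, then $x\precsim y$. This combines almost unperforation \cite[Theorem 4.5]{RordamZ} with \cite[Propositions 4.2 and 6.2]{ERS} and the linearity of quasitraces (\cite{Haagerup} and \cite[Remark 2.29]{BK}).
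\end{enumerate}
If $A$ is unital and $y$ is full, then $d_\tau(y)=\infty$ for every unbounded $\tau$. In this case, (Z3) with $t=1-\frac1N$ gives
\begin{equation} \label{eqn:gap}
d_\tau(x)+1\le d_\tau(y)\text{ for every }\tau\in T(A)\quad\implies\quad x\precsim y.
\end{equation}

The first lemma holds for any unital $\cs$-algebra, but gives no control over matrix sizes. Its first step is a device of Phillips \cite{Phillips}.

\begin{lemma} \label{lemma:section}
Let $v$ be a unitary in a unital $\cs$-algebra $D$ with $[v]=0$ in $K_1(D)$, and let $\eps>0$. Then, there is a positive contraction $e$ in some $M_N(D)$ such that $\|\exp(2\pi\ii e)-v\oplus1\|<\eps$.
\end{lemma}

\begin{proof}
For any unitary $w$ and small $t>0$, the unitary
\[
\begin{pmatrix}w\cos t&-\sin t\\ \sin t&w^*\cos t\end{pmatrix}
\]
is close to $w\oplus w^*$ and has real part at most $\cos t$. Its spectrum omits $1$, so it is of the form $\exp(2\pi\ii e)$ with $0\le e\le1$. Now choose unitaries $w=w_0=v\oplus1$, $w_1,\dots,w_k=1$ with consecutive terms close together. Then,
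\[
w\oplus\bigoplus_{j=1}^k(w_j^*\oplus w_j)\quad\text{is close to}\quad\bigoplus_{j=0}^{k-1}(w_j\oplus w_j^*)\oplus1.
\]
So there are positive contractions $e_1$ and $e_2$ for which
\begin{equation} \label{eqn:stable}
w\oplus\exp(2\pi\ii e_1)=\exp(2\pi\ii e_2)
\end{equation}
holds up to an arbitrarily small error. Take a sequence of such choices with errors tending to zero, and work in a quotient $\prod_kM_{N_k}(D)/\bigoplus_kM_{N_k}(D)$, where \eqref{eqn:stable} is exact. Positive contractions lift, so it suffices to find a positive contraction $e$ in this quotient with $\exp(2\pi\ii e)=w\oplus1\oplus1$.

For $f\in C_0(0,1)$, let $f^\flat$ be the function on the circle with $f^\flat(\exp(2\pi\ii t))=f(t)$. By \eqref{eqn:stable},
\begin{equation} \label{eqn:flat}
f(e_2)=f^\flat(w)\oplus f(e_1).
\end{equation}
Let $f_0(t)=(t-t^2)^{1/2}$, and set
\[
z=\begin{pmatrix}0\\f_0(e_1)\end{pmatrix},\qquad e=\begin{pmatrix}e_2&z\\z^*&1-e_1\end{pmatrix}.
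\]
Applying \eqref{eqn:flat} to $f_0$ and $tf_0$ gives $e_2z=ze_1$, and then $e-e^2=(f_0^2)^\flat(w)\oplus0\oplus0$. In particular, $0\le e\le1$. It also follows from \eqref{eqn:flat} that
\[
e\,(f^\flat(w)\oplus0\oplus0)=(tf)^\flat(w)\oplus0\oplus0
\]
for every $f\in C_0(0,1)$. Hence, $f(e)=f^\flat(w)\oplus0\oplus0$ whenever $f$ is a polynomial multiple of $t-t^2$, and so for all $f\in C_0(0,1)$. Take $f(t)=\exp(2\pi\ii t)-1$.
\end{proof}

A bound on the determinant allows us to discard all but a bounded part of $e$.

\begin{lemma} \label{lemma:short}
Let $D$ be unital, exact and $\js$-stable, let $v\in D$ be a unitary, and let $M\in\nn$. Suppose that there is a piecewise smooth path $\omega$ in $\uu_\infty(D)$ from $1$ to $v$ with $|\Det_\tau\omega|\le M$ for every $\tau\in T(D)$. Then, there is a positive contraction $\tilde e\in M_{2M+7}(D)$ such that $\|\exp(2\pi\ii\tilde e)-v\oplus1\|<1$.
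\end{lemma}

\begin{proof}
Throughout, $\tau$ ranges over $T(D)$. Let $\eta=\frac1{100}$, and take $e$ from Lemma~\ref{lemma:section} with $\eps=1-\cos\pi\eta$. Comparing real parts, we see that
\[
(1-\cos(2\pi e)-\eps)_+\precsim1-\mathrm{Re}\,v\precsim1_D.
\]
This means that
\begin{equation} \label{eqn:middle}
\mu^e_\tau\big((\tfrac\eta2,1-\tfrac\eta2)\big)\le1.
\end{equation}
Let $e'=f(e)$, where $f$ is $0$ on $[0,\eta]$, is $1$ on $[1-\eta,1]$ and is linear in between. Then $\|\exp(2\pi\ii e')-v\oplus1\|<\frac14$, so $v\oplus1=\exp(2\pi\ii e')\exp(2\pi\ii h)$ for a self-adjoint $h$ with $\|h\|<\frac12$. By \eqref{eqn:middle}, $d_\tau(|h|)\le2$, whence $|\tau(h)|\le1$.

The path $\exp(2\pi\ii te')\exp(2\pi\ii th)$ differs from $\omega$ by a loop. Write the class of this loop as $[p]-k[1_D]$, where $p$ is a full projection and $k>M+3$, so that
\[
\Det_\tau\omega=\tau(e')+\tau(h)+\tau(p)-k.
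\]
Replace $e$ by $e\oplus p$, and so $e'$ by $e'\oplus p$. This preserves \eqref{eqn:middle} and the norm estimate, and we now have $|\tau(e')-k|\le M+1$.

The element $y=(e-(1-\eta))_+$ is full and satisfies $e'y=y$. By \eqref{eqn:middle},
\[
d_\tau(y)\le\tau(e')\le d_\tau(e')\le d_\tau(y)+1.
\]
Thus, $d_\tau(y)\ge k-M-2$ and $d_\tau(e')\le k+M+2$. By \eqref{eqn:gap}, $\her(y)$ contains a projection $q$ equivalent to $1_{k-M-3}$. Since $e'q=q$, the element $e''=e'-q$ is a positive contraction with
\[
\exp(2\pi\ii e'')=\exp(2\pi\ii e')\quad\text{and}\quad d_\tau(e'')\le2M+5.
\]

Let $p_0=1_D\oplus0$ and $x=(1-p_0)e''(1-p_0)$. Then $e''\in\her(p_0+x)$, and $x\precsim1_{2M+6}$ by \eqref{eqn:gap}. For small $t>0$, we can approximate $e''$ as well as we like by a positive contraction in $\her(p_0+(x-t)_+)$. Write $(x-t)_+=z^*z$ with $zz^*\in0\oplus M_{2M+6}(D)$. The polar decomposition of $p_0+z$ gives a $^*$-homomorphism $\her(p_0+(x-t)_+)\to M_{2M+7}(D)$ that is the identity on the corner $D\oplus0$. This corner contains $(v\oplus1)-1$, so the image $\tilde e$ of the approximant is as required.
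\end{proof}

\begin{proposition} \label{prop:products}
Let $(D_\alpha)$ be a family of exact, $\js$-stable $\cs$-algebras, not necessarily unital, and let $\DD=\prod_\alpha D_\alpha$.
\begin{enumerate}[(1)]
\item \label{it:prod1} The map $K_0(\DD)\to\prod K_0(D_\alpha)$ is injective, and the map $K_1(\DD)\to\prod K_1(D_\alpha)$ is surjective.
\item \label{it:prod2} Let $v=(v_\alpha)\in\uu_N(\DD)$, and let $\omega_\alpha$ be a piecewise smooth path in $\uu_\infty(D_\alpha)$ from $1$ to $v_\alpha$. Suppose that $\Det_\tau\omega_\alpha$ is bounded, uniformly over all $\alpha$ and all traces $\tau$ on $D_\alpha$ of norm at most one. Then, there is a path in $\uu_\infty(\DD)$ from $1$ to $v$ whose coordinates are homotopic to the paths $\omega_\alpha$ with fixed endpoints.
\end{enumerate}
\end{proposition}

\begin{proof}
The algebra $D_\alpha\cong D_\alpha\otimes\js$ is an ideal of $D_\alpha^+\otimes\js$, where $D_\alpha^+$ is the forced unitisation, and it is the kernel of the canonical retraction $\pi$ onto $1\otimes\js$. These split extensions give a split extension of products. Moreover, $w\mapsto w\pi(w)^*$ retracts the unitary groups of the larger algebras onto those of the ideals, compatibly with products. We may therefore assume that each $D_\alpha$ is unital.

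(1) Let $p,q\in M_N(\DD)$ be projections with $[p_\alpha]=[q_\alpha]$ for every $\alpha$. By (Z2), $p_\alpha\oplus1$ is equivalent to $q_\alpha\oplus1$, so $p\oplus1$ is equivalent to $q\oplus1$. The statement about $K_1$ is immediate from (Z2).

(2) By Lemma~\ref{lemma:short}, applied to the algebras $M_N(D_\alpha)$, there is a piecewise smooth path $\omega'$ from $1$ to $v$ in $\uu_\infty(\DD)$. The paths $\omega_\alpha$ and $\omega'_\alpha$ differ by a class $x_\alpha\in K_0(D_\alpha)$, and there is $M\in\nn$ with $|\tau(x_\alpha)|\le M$ for all $\alpha$ and $\tau\in T(D_\alpha)$. Write $x_\alpha=[p]-k[1]$. By \eqref{eqn:gap}, $p\oplus1_{M+1}$ is equivalent to $1_k\oplus p_\alpha$ for some projection $p_\alpha$. As $\tau(p_\alpha)\le2M+1$, a second use of \eqref{eqn:gap} lets us take $p_\alpha\in M_{2M+2}(D_\alpha)$. So the family $(x_\alpha)$ is the image of $[(p_\alpha)]-(M+1)[1]\in K_0(\DD)$, and we correct $\omega'$ by a loop in this class.
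\end{proof}

\section{Tame fillings} \label{section:fillings}

An $r$-homotopy takes its values in ideals, on which the relevant traces are unbounded. We need to move it into hereditary subalgebras while keeping track of its Chern forms. The following Banach algebras allow us to do this.

Let $E$ be a unital, separable, exact, $\js$-stable $\cs$-algebra, let $D\subseteq E$ be a hereditary subalgebra, and let $I$ be the closed ideal that $D$ generates. Let $L(D)$ be the set of sums
\[
z=\sum_{k=1}^\infty x_kd_ky_k\qquad\Big(x_k,y_k\in E,\ d_k\in D,\ \sum_k\|x_k\|\|d_k\|\|y_k\|<\infty\Big),
\]
normed by the infimum of the last sum. This is a Banach $^*$-algebra, it is an algebraic ideal of $E$, and it is dense in $I$. Let $\tr_D$ be the set of $\tau\in\tr(E)$ whose restriction to $D$ has norm at most one. We record three properties.

\begin{enumerate}[(L1)]
\item Each $\tau\in\tr_D$ defines a contractive tracial functional on $L(D)$, because $\tau(|xdy|)\le\|x\|\|y\|\tau(|d|)$. Every trace on $D$ of norm at most one is the restriction of some $\tau\in\tr_D$: induce it to the Morita equivalent algebra $I$ \cite{CZ}, and give it the value $\infty$ outside $I$.
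\item For $z\in L(D)$, there is $h\in D$ with $\tau(h)=\tau(z)$ for all $\tau\in\tr_D$. Indeed, factor $d_k=d_k'd_k''$ in $D$ with $\|d_k'\|\|d_k''\|=\|d_k\|$, and take $h=\sum_kd_k''y_kx_kd_k'$.
\item The inclusion $\uu_\infty(D)\to\uu_\infty(L(D))$ is a weak homotopy equivalence. Indeed, both groups include into $\uu_\infty(I)$ by weak homotopy equivalences. For the first, this is Morita invariance of $K$-theory. For the second, it is the density theorem for dense, inverse-closed Banach subalgebras \cite[Th\'eor\`eme A.2.1]{Bost}, together with polar decomposition.
\end{enumerate}

A map on a compact polyhedron is \emph{piecewise smooth} if it is smooth on each closed simplex of some rectilinear triangulation. By linear interpolation and polar decomposition, a continuous map into any of our unitary groups can be approximated by piecewise smooth maps. This can be done without changing it on a subpolyhedron where it is already piecewise smooth. Stokes' theorem applies to the Chern forms of piecewise smooth maps into $\uu_N(L(D))$, for any $\tau\in\tr_D$.

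For the rest of the section, $(D_\alpha\subseteq E_\alpha)$ is a family of such pairs and $\DD=\prod_\alpha D_\alpha$. By (Z1), Proposition~\ref{prop:products} applies to it.

\begin{definition} \label{def:tame}
A family of maps $f_\alpha\colon Y\to\uu_\infty(D_\alpha)$ on a compact polyhedron $Y$ is \emph{tame} if the $f_\alpha$ are the coordinates of a single piecewise smooth map $Y\to\uu_N(\DD)$, for some $N$. We write $O(1)$ for a quantity that is bounded uniformly in $\alpha$ and $\tau\in\tr_{D_\alpha}$.
\end{definition}

The members of a tame family have a common matrix size and a common Lipschitz constant, so the integrals of their Chern forms are $O(1)$.

We use Bott periodicity in the following form. Let $\beta$ be a piecewise smooth projection-valued function on an even sphere $\sphere^{2l}$ with base point $y_0$, such that $[\beta]-[\beta(y_0)]$ generates the reduced $K$-theory of the sphere. For a $\cs$-algebra $A$ and $v\in\uu_\infty(A)$, define
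\[
\kappa(v)(y)=\big(1+(v-1)\otimes\beta(y)\big)\big(1+(v^*-1)\otimes\beta(y_0)\big).
\]
Then, $\kappa$ is a weak homotopy equivalence from $\uu_\infty(A)$ to the space of based maps $\sphere^{2l}\to\uu_\infty(A)$. We may model the sphere either as the boundary of a cube, or as a cube with its boundary collapsed.

\begin{lemma} \label{lemma:bott}
There is a Laurent polynomial $P$ with $P(1)=0$, depending only on $\beta$, such that
\[
\int_{[0,1]\times\sphere^{2l}}\ch^\tau_{2l+1}(\kappa(\omega))=\pm\Det_\tau\omega+\tau(P(\omega(1)))
\]
for every bounded trace $\tau$ on $A$ and every piecewise smooth path $\omega$ in $\uu_\infty(A)$ with $\omega(0)=1$. The sign also depends only on $\beta$.
\end{lemma}

\begin{proof}
The unitary $\kappa(\omega)$ is a Laurent polynomial in $\omega$ whose coefficients are scalar matrix functions of $y$. Each term of the Chern form contains exactly one derivative along the path. By the trace identity, integration over the sphere therefore yields $\frac1{2\pi\ii}\tau(Q(\omega)\omega^*\dot\omega)\,dt$, where $Q$ is a Laurent polynomial depending only on $\beta$. For $k\ne0$, the function $\tau(\omega^k\omega^*\dot\omega)$ is the derivative of $\frac1k\tau(\omega^k-1)$, and these terms produce $P$. The constant term of $Q$ is $\pm1$, because $\kappa$ takes the scalar loop $\exp(2\pi\ii t)$ to a generator of $\pi_{2l+1}(\uu_\infty(\mathbb{C}))$.
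\end{proof}

\begin{proposition} \label{prop:filling}
Let $Y=[0,1]^j$, where $j\ge1$, and let $Y^\sqcup=(\{0\}\times Y)\cup([0,1]\times\partial Y)$. Let $f_\alpha\colon Y^\sqcup\to\uu_\infty(L(D_\alpha))$ be piecewise smooth maps that are tame on $\{1\}\times\partial Y$.
\begin{enumerate}[(1)]
\item \label{it:odd} If $j$ is odd and $\int_{Y^\sqcup}\ch_j^\tau(f_\alpha)=O(1)$, then the $f_\alpha$ have piecewise smooth extensions $F_\alpha\colon[0,1]\times Y\to\uu_\infty(L(D_\alpha))$ that are tame on $\{1\}\times Y$.
\item \label{it:even} If $j$ is even, then such extensions always exist. Given any self-adjoint elements $z_\alpha\in L(D_\alpha)$, they can be chosen so that
\[
\int_{[0,1]\times Y}\ch^\tau_{j+1}(F_\alpha)=\tau(z_\alpha)+O(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The space $Y^\sqcup$ is a $j$-disc with boundary $\{1\}\times\partial Y$, and the boundary values form a map $\partial f\colon\partial Y\to\uu_\infty(\DD)$. To obtain the extensions, it is enough to find a continuous map $Y\to\uu_\infty(\DD)$ that extends $\partial f$ and whose coordinates are homotopic to the $f_\alpha$ relative to the boundary. Call such a map a \emph{filling}. After multiplying by a fixed element of $\uu_\infty(\DD)$, we may assume that $\partial f$ takes the base point to $1$.

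(1) By Bott periodicity, $\partial f$ is homotopic to $\kappa(v)$ for some $v\in\uu_N(\DD)$. Attach a piecewise smooth homotopy to the disc as a collar. This changes the integrals by $O(1)$ and does not affect the existence of a filling, so we may assume that $\partial f=\kappa(v)$. We can then view $f_\alpha$ as a path of based maps from the constant map to $\kappa(v_\alpha)$. By (L3) and Bott periodicity, this path is homotopic with fixed endpoints to $\kappa(\omega_\alpha)$, for some piecewise smooth path $\omega_\alpha$ in $\uu_\infty(D_\alpha)$ from $1$ to $v_\alpha$. Since $N$ is fixed, $\tau(P(v_\alpha))=O(1)$. So Stokes' theorem and Lemma~\ref{lemma:bott} show that $\Det_\tau\omega_\alpha=O(1)$. By (L1), this is the hypothesis of Proposition~\ref{prop:products}\eqref{it:prod2}. Applying $\kappa$ to the path that it provides, we obtain a filling.

(2) The class of $\partial f$ in $\pi_{j-1}(\uu_\infty(\DD))=K_0(\DD)$ vanishes in each $K_0(D_\alpha)$, by (L3). By Proposition~\ref{prop:products}\eqref{it:prod1}, $\partial f$ therefore extends over $Y$. The coordinates of an extension differ from the $f_\alpha$ by elements of $\pi_j(\uu_\infty(D_\alpha))=K_1(D_\alpha)$. By the same proposition, these elements come from a single element of $\pi_j(\uu_\infty(\DD))$. Correcting the extension by it gives a filling, and hence maps $F_\alpha$.

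The integral of $\ch^\tau_{j+1}(F_\alpha)$ is real, and it is the value of $\tau$ at an element of $L(D_\alpha)$ that does not depend on $\tau$. By (L2), there is a self-adjoint $h_\alpha\in D_\alpha$ with
\[
\tau(h_\alpha)=\tau(z_\alpha)-\int\ch^\tau_{j+1}(F_\alpha)\qquad(\tau\in\tr_{D_\alpha}).
\]
Identify $Y/\partial Y$ with $\sphere^j$, and let $V_\alpha(t,y)=\kappa(\exp(\pm2\pi\ii th_\alpha))(y)$, with the sign from Lemma~\ref{lemma:bott}. Then $V_\alpha=1$ on $Y^\sqcup$, and $\int\ch^\tau_{j+1}(V_\alpha)=\tau(h_\alpha)+O(1)$. The norms of the $h_\alpha$ may be unbounded, but the unitaries $\exp(\pm2\pi\ii h_\alpha)$ form an element of $\uu_1(\DD)$, so $(V_\alpha)$ is tame on $\{1\}\times Y$.

The products $F_\alpha V_\alpha$ are therefore also extensions of the $f_\alpha$ that are tame on $\{1\}\times Y$. Consider the homotopy $(F_\alpha\oplus1)R_s(V_\alpha\oplus1)R_s^*$ from $F_\alpha V_\alpha\oplus1$ to $F_\alpha\oplus V_\alpha$, where $R_s$ is a scalar rotation. It is stationary on $Y^\sqcup$, and on $\{1\}\times Y$ it is tame after a permutation of the rows and columns. By Stokes' theorem,
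\[
\int\ch^\tau_{j+1}(F_\alpha V_\alpha)=\int\ch^\tau_{j+1}(F_\alpha)+\int\ch^\tau_{j+1}(V_\alpha)+O(1)=\tau(z_\alpha)+O(1).\qedhere
\]
\end{proof}

\section{The upper bound} \label{section:orbits}

\begin{theorem} \label{thm:upper}
For every $n$ and $K$, there is a constant $C$ with the following property. If $a$ and $b$ are $n$-tuples in a unital, separable, exact, $\js$-stable $\cs$-algebra, and if $W_\infty(a,b)<r$ and $\Delta_r(a,b)<K$, then $\dlip(a,b)\le Cr$.
\end{theorem}

We may take $r=1$. Let $a^i$ and $b^i$ be tuples in algebras $B_i$ that satisfy the hypotheses, for $i\in\nn$. It suffices to show that, for any such sequence,
\begin{equation} \label{eqn:target}
\sup_{i}\dlip(a^i,b^i)<\infty.
\end{equation}
We fix the sequence for the rest of the section, and set
\[
E_i=M_2(B_i),\qquad c^i=a^i\oplus b^i,\qquad R=1+\sqrt n.
\]
For an open set $U\subseteq\rr^n$, let $E_i(U)$ be the hereditary subalgebra of $E_i$ generated by $\{f(c^i)\mid f\in C_0(U)\}$. A matrix over $E_i(U)$ is said to be \emph{supported in $U$}. We regard $u_{a^i,1}\oplus1$ and $1\oplus u_{b^i,1}$ as matrices over $E_i$, with the two summands placed in the two diagonal corners of $E_i$.

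\subsection{Taming the homotopies}

\begin{lemma} \label{lemma:tame}
There are $N\in\nn$ and homotopies $G_i\colon[0,1]\times\rr^n\to\uu_N(E_i)$ from $u_{a^i,1}\oplus1$ to $1\oplus u_{b^i,1}$, with a common Lipschitz constant, such that $G_i(s,\lambda)-1$ is supported in $O(\lambda,R)$.
\end{lemma}

\begin{proof}
For each $i$, choose a $1$-homotopy and forms $\gamma^i_k$ that satisfy \eqref{eqn:flux}, and place them in the upper left corner of $E_i$. Follow the homotopy by the rotation of Lemma~\ref{lemma:rotation} with $w=1$. We obtain a homotopy $H_i$ from $u_{a^i,1}\oplus1$ to $1\oplus u_{b^i,1}$ that still satisfies \eqref{eqn:flux}.

Decompose $\rr^n$ into the closed unit cubes of the integer lattice and their faces. We identify each $k$-cell $\sigma$ with $[0,1]^k$, and orient it, by listing its free coordinates in increasing order. Let $D_{i,\sigma}=E_i(\sigma_1)$, where $\sigma_1$ is the open $1$-neighbourhood of $\sigma$. If $\sigma'$ is a face of $\sigma$, then $D_{i,\sigma'}\subseteq D_{i,\sigma}$, the inclusion $L(D_{i,\sigma'})\subseteq L(D_{i,\sigma})$ is contractive, and $\tr_{D_{i,\sigma}}\subseteq\tr_{D_{i,\sigma'}}$. Tameness and $O(1)$ will refer to families indexed by the pairs $(i,\sigma)$ with $\sigma$ of a given dimension.

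The functions \eqref{eqn:generators}, placed in any corner of $E_i$, restrict to smooth maps $\sigma\to L(D_{i,\sigma})$. So $H_i$ restricts to a piecewise smooth map $[0,1]\times\sigma\to\uu_\infty(L(D_{i,\sigma}))$, and the $\gamma^i_k$ restrict to smooth $L(D_{i,\sigma})$-valued forms. The restrictions of $H_i$ to $\{0\}\times\sigma$ and $\{1\}\times\sigma$ are tame, since the derivatives of $g$ are bounded. If $\tau\in\tr_{D_{i,\sigma}}$ and $\lambda\in\sigma$, then $m_\tau(\lambda,1)\le1$. Hence, for cells of even dimension $k$, \eqref{eqn:flux} gives
\begin{equation} \label{eqn:cellflux}
\int_{[0,1]\times\sigma}\ch^\tau_{k+1}(H_i)+\tau\Big(\int_{\partial\sigma}\gamma^i_{k-1}\Big)=O(1).
\end{equation}

By induction on $k=\dim\sigma$, we construct piecewise smooth maps
\[
F_i=F_i(t,s,\lambda)\colon[0,1]\times[0,1]\times\sigma\to\uu_\infty(L(D_{i,\sigma})),
\]
compatible with passage to faces, such that:
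\begin{enumerate}[(a)]
\item $F_i(t,s,\lambda)=H_i(s,\lambda)$ if $t=0$ or $s\in\{0,1\}$;
\item the restrictions to $t=1$ are tame;
\item if $k$ is odd, then $\int_{[0,1]^2\times\sigma}\ch^\tau_{k+2}(F_i)=-\tau\big(\int_\sigma\gamma^i_k\big)+O(1)$.
\end{enumerate}
Suppose that this has been done in dimensions less than $k$, and let $Y=[0,1]\times\sigma$, a cube of dimension $k+1$. Condition (a) and the previous steps determine $F_i$ on $Y^\sqcup$, and these maps are tame on $\{1\}\times\partial Y$.

If $k$ is odd, then we apply Proposition~\ref{prop:filling}\eqref{it:even} with $z_{i,\sigma}=-\int_\sigma\gamma^i_k$. If $k$ is even, then we orient $Y^\sqcup$ as part of the boundary of $[0,1]\times Y$. The faces $s=0$ and $s=1$ contribute nothing to the integral of the Chern form, since $F_i$ does not depend on $t$ there. So
\[
\int_{Y^\sqcup}\ch^\tau_{k+1}(F_i)=-\int_{[0,1]\times\sigma}\ch^\tau_{k+1}(H_i)+\int_{[0,1]^2\times\partial\sigma}\ch^\tau_{k+1}(F_i).
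\]
By (c) for the $2k$ faces of $\sigma$ and by \eqref{eqn:cellflux}, this is $O(1)$. We can therefore apply Proposition~\ref{prop:filling}\eqref{it:odd}. This completes the induction, and we set $G_i=F_i(1,\cdot,\cdot)$. The assertion about supports holds because $\sigma_1\subseteq O(\lambda,R)$ for $\lambda\in\sigma$.
\end{proof}

\subsection{Wrapping around a torus}

Let $\roe_0$ be the $^*$-algebra of those $(x_i)\in\prod_iE_i$ for which
\[
\sup\{\|[x_i,f(c^i)]\|\mid i\in\nn,\ f\colon\rr^n\to\rr\text{ is $1$-Lipschitz}\}<\infty,
\]
and let $\roe$ be its norm closure. It contains the projections $p=(1\oplus0)_i$ and $q=(0\oplus1)_i$.

Suppose that $x\in E_i$ is a sum of elements supported in pairwise disjoint balls of radius $R+1$. Then, $\|x\|$ is the largest norm of a summand. The commutators of the summands with $f(c^i)$ are supported in the same balls, and on each ball we may subtract from $f$ its value at the centre. So $\|[x,f(c^i)]\|\le2(R+1)\|x\|$ for $1$-Lipschitz $f$. Thus, \emph{every bounded sequence of such sums belongs to $\roe_0$}. Fix an integer $\ell>2R+2$.

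\begin{lemma} \label{lemma:class}
$[p]=[q]$ in $K_0(\roe)$.
\end{lemma}

\begin{proof}
Let $\torus=\rr^n/\ell\zz^n$, and define
\[
\widehat G_i(s,\lambda)=1+\sum_{\nu\in\ell\zz^n}\big(G_i(s,\lambda+\nu)-1\big).
\]
The summands have disjoint supports and only finitely many are nonzero, so this is a unitary. If $|\lambda-\lambda'|\le1$, then the differences $G_i(s,\lambda+\nu)-G_i(s',\lambda'+\nu)$ are supported in the disjoint balls $O(\lambda+\nu,R+1)$. So the $\widehat G_i$ have a common Lipschitz constant. Together, they form a path of unitaries in $M_N(C(\torus)\otimes\roe)$.

Let $\widehat g$ be obtained from $g$ in the same way, and let $w(\lambda,x)=\widehat g(x-\lambda)$, a unitary matrix over $C(\torus)\otimes C(\torus)$. Define $^*$-homomorphisms $\varphi_a,\varphi_b\colon C(\torus)\to\roe$ by
\[
\varphi_a(f)=(f(a^i)\oplus0)_i,\qquad\varphi_b(f)=(0\oplus f(b^i))_i.
\]
The endpoints of our path represent $(\mathrm{id}\otimes\varphi_a)_*[w]$ and $(\mathrm{id}\otimes\varphi_b)_*[w]$, so these classes agree in $K_1(C(\torus)\otimes\roe)$.

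For every $\cs$-algebra $A$, there is a natural decomposition $K_*(C(\sphere^1)\otimes A)\cong K_*(A)\oplus K_{*+1}(A)$. Projecting $n$ times onto the second summand gives a natural map
\[
\pi_!\colon K_1(C(\torus)\otimes A)\to K_0(A).
\]
For $A=C(\torus)$, the Chern character converts $\pi_!$ into integration over the first torus, up to sign. The class of $\widehat g$ is the pullback of a generator under a map $\torus\to\sphere^n$ of degree one. So the Chern character of $w$ is the class of $\pm\ell^{-n}\bigwedge_{j}(dx_j-d\lambda_j)$, whose integral over $\lambda$ is the constant $\pm1$. Since $K_0(C(\torus))$ is torsion free, $\pi_![w]=\pm[1]$. By naturality,
\[
[p]=(\varphi_a)_*[1]=(\varphi_b)_*[1]=[q].\qedhere
\]
\end{proof}

The Wasserstein distance is needed only for the next step.

\begin{lemma} \label{lemma:full}
The projections $p$ and $q$ are full in $\roe$.
\end{lemma}

\begin{proof}
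Choose a real function $h\in C_c(O(0,R))$ with $\sum_{\nu\in\zz^n}h(x-\nu)^2=1$ for all $x$. Let $f_\nu$ and $f'_\nu$ be positive continuous functions that are nonzero exactly on $O(\nu,R)$ and $O(\nu,R+1)$, respectively. Since $W_\infty(a^i,b^i)<1$, (Z3) with $t=\frac12$ gives
\[
f_\nu(b^i)\precsim f'_\nu(a^i)\oplus f'_\nu(a^i).
\]
Take $\eps>0$ such that $f_\nu>\eps$ on the support of $h(\cdot-\nu)$. There is a column $z$ of length two over $B_i$ with $z^*z=(f_\nu(b^i)-\eps)_+$ and $zz^*\in M_2(\her(f'_\nu(a^i)))$. Multiply it on the right by a suitable function of $b^i$, and place each entry in the upper right corner of $E_i$. We obtain contractions $x_{i,\nu,1}$ and $x_{i,\nu,2}$ in that corner, supported in $O(\nu,R+1)$, with
\[
x_{i,\nu,1}^*x_{i,\nu,1}+x_{i,\nu,2}^*x_{i,\nu,2}=0\oplus h(b^i-\nu)^2.
\]
For each coset $\Lambda\in\zz^n/\ell\zz^n$ and $k\in\{1,2\}$, the sequence $x_{\Lambda,k}=(\sum_{\nu\in\Lambda}x_{i,\nu,k})_i$ belongs to $p\roe_0q$. These finitely many elements satisfy $\sum_{\Lambda,k}x_{\Lambda,k}^*px_{\Lambda,k}=q$. As $p+q=1$, it follows that $p$ is full. By symmetry, so is $q$.
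\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemmas~\ref{lemma:class} and~\ref{lemma:full} and by (Z2), there is $v\in\roe\otimes\js$ with $vv^*=p\otimes1$ and $v^*v=q\otimes1$. The upper right entry of its $i$th coordinate is a unitary in $B_i\otimes\js$. Approximate $v$ to within $\frac1{10}$ by an element of the algebraic tensor product of $\roe_0$ and $\js$, and let $y_i\in B_i\otimes\js$ be the corresponding entries. Writing $x$ for $x\otimes1$, there is a constant $M$ such that
\[
\|f(a^i)y_i-y_if(b^i)\|\le M
\]
for every $i$ and every $1$-Lipschitz function $f\colon\rr^n\to\rr$. It follows that $\|[y_i^*y_i,f(b^i)]\|\le3M$. Since $\|y_i^*y_i-1\|<\frac14$, the binomial series gives $\|[(y_i^*y_i)^{-1/2},f(b^i)]\|\le3M$. So the unitary $u_i=y_i(y_i^*y_i)^{-1/2}$ satisfies
\[
\|f(a^i)-u_if(b^i)u_i^*\|\le5M.
\]
Finally, fix $i$ and apply the maps $\theta_k\colon B_i\otimes\js\to B_i$ of (Z1). We may assume that $f(0)=0$, and then the elements $f(a^i)$ and $f(b^i)$ range over a compact set, on which $\theta_k(x\otimes1)\to x$ uniformly. Hence $\dlip(a^i,b^i)\le5M$, which proves \eqref{eqn:target}.
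\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:a}]
The first inequality follows from Proposition~\ref{prop:lower}. The second holds because the coordinate functions are $1$-Lipschitz. The third is Theorem~\ref{thm:upper} with $K=2$.
\end{proof}

\section{The geometry of embedding spaces} \label{section:embeddings}

\subsection{Unitary distances}

For a compact metric space $(X,\rho)$, the canonical nucleus $\mathcal{D}$ of \cite{JacelonLyre} consists of the real $1$-Lipschitz functions whose norm is at most a fixed number, this number being at least half the diameter of $X$. The associated unitary distance is
\[
d_U(\varphi,\psi)|_{\mathcal{D}}=\sup_{F\subseteq\mathcal{D}\text{ finite}}\ \inf_{u\in\uu(B)}\ \max_{f\in F}\|\varphi(f)-u\psi(f)u^*\|.
\]

\begin{proof}[Proof of Theorem~\ref{thm:b}]
(1) The coordinate functions generate $C(X)$, so $\varphi$ and $\psi$ are approximately unitarily equivalent exactly when $d_U(a,b)=0$. In that case, they agree on lower semicontinuous traces, and the index and flux vanish at every scale by Proposition~\ref{prop:lower}. Conversely, if they agree on traces, then $W_\infty(a,b)=0$. If the flux also vanishes, then Theorem~\ref{thm:upper} applies with $K=1$ and every $r>0$.

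(2) Suppose that $t^{-1}\rho(x,y)\le|x-y|\le t\rho(x,y)$ on $X$. After division by $t$ and subtraction of constants, the coordinate functions belong to $\mathcal{D}$. Every element of $\mathcal{D}$ extends to a $t$-Lipschitz function on $\rr^n$. Therefore,
\[
t^{-1}d_U(a,b)\le d_U(\varphi,\psi)|_{\mathcal{D}}\le t\,\dlip(a,b),
\]
and Theorem~\ref{thm:a} applies.
\end{proof}

\begin{remark}
Approximate unitary equivalence is tested on finite sets. So the first part of Theorem~\ref{thm:b} holds for every compact Hausdorff space $X$, provided that the index and flux conditions are imposed on the images of all finite tuples in $C(X,\rr)$.
\end{remark}

\subsection{Traceless algebras and convex spectra}

For the convex case we need Lazar's selection theorem \cite[Theorem 3.1]{Lazar}. Let $S$ be a lower semicontinuous map from a Choquet simplex to the nonempty closed convex subsets of a Fr\'echet space, and suppose that the graph of $S$ is convex. The theorem says that $S$ has a continuous affine selection.

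\begin{proof}[Proof of Theorem~\ref{thm:c}]
(1) Every $\tau\in\tr(B)$ is zero on some closed ideal $I$ and infinite elsewhere. For this trace, $\mu^a_\tau(U)$ is infinite if $U$ meets $\spec(a+I)$ and is zero otherwise. Hence, $W_\infty(a,b)=h$. If $m_\tau(\lambda,r)$ is finite, then $\tau$ vanishes on $I_r(\lambda)$ and both sides of \eqref{eqn:flux} are zero. So $\Delta_r(a,b)=0$ whenever $\ind_r(a,b)=0$, and the stated infimum is $\delta(a,b)$.

(2) Proposition~\ref{prop:lower} gives one inequality. For the other, by rescaling and Theorem~\ref{thm:upper}, it suffices to bound $\Delta_1(a,b)$ in terms of $n$ when $W_\infty(a,b)<\frac14$.

The hypothesis says that $f(a)$ and $f(b)$ are full unless $f$ vanishes on $X$. So $J_1=C_0(X_1)\otimes B$, and a partition of unity shows that $\jj_1=C_c^\infty(X_1,B)$. Since $X_1$ is open and convex, the inclusion $J_1\subseteq C_0(\rr^n)\otimes B$ is an isomorphism on $K$-theory. In the larger algebra, shrinking $a$ and $b$ to zero connects $u_{a,1}$ to $u_{b,1}$. Hence $\ind_1(a,b)=0$, and there is a $1$-homotopy $H$. It equals $1$ outside a compact subset of $X_t$, for some $t\in(\frac12,1)$.

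An unbounded trace has $m_\tau(\lambda,1)=\infty$ for all $\lambda\in X_1$, so \eqref{eqn:flux} only has to be checked for $\tau\in T(B)$. Fix an even $k<n$ and write $\Phi^\tau=\Phi^\tau_k(H)$. By Strassen's theorem \cite{Strassen}, the probability measures $\mu^a_\tau$ and $\mu^b_\tau$ have a coupling $\pi_\tau$ that is concentrated on the pairs $(x,y)$ with $|x-y|\le\frac14$. Let $\Psi^{x,y}$ be the form $\Phi_k$ of the scalar homotopy $g((1-s)x+sy-\lambda)$, and let $\Psi^\tau=\int\Psi^{x,y}\,d\pi_\tau(x,y)$. Then,
\[
|\Psi^\tau(\lambda)|\le K\mu^a_\tau(O(\lambda,\tfrac12))
\]
for a constant $K$ depending only on $n$, and $d\Psi^\tau=d\Phi^\tau$ by \eqref{eqn:continuity}. The compactly supported cohomology of the convex open set $X_t$ vanishes in degrees less than $n$. So $\Psi^\tau=\Phi^\tau$ if $k=0$, in which case we are done. Otherwise, $\Psi^\tau=\Phi^\tau+d\gamma$ for some smooth real form $\gamma$ supported in $X_t$.

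It remains to realise these forms simultaneously for all $\tau$. Choose $\chi\in C_c(O(0,1))$ with $0\le\chi\le1$ and $\chi=1$ on a neighbourhood of the closure of $O(0,t)$. By fullness, $\tau(\chi(a-\lambda))>0$ for $\lambda\in\overline{X_t}$. In the Fr\'echet space of smooth real $(k-1)$-forms supported in $\overline{X_t}$, let $S(\tau)$ be the set of $\gamma$ such that
\[
|\Phi^\tau(\lambda)+d\gamma(\lambda)|<(K+1)\,\tau(\chi(a-\lambda))\quad\text{for every }\lambda\in\overline{X_t}.
\]
We have just seen that $S(\tau)$ is nonempty. The graph of $S$ is convex, and $\{\tau\mid\gamma\in S(\tau)\}$ is open for each $\gamma$. So Lazar's theorem gives a continuous affine selection $\tau\mapsto\gamma^\tau\in\overline{S(\tau)}$. This selection is a smooth form with coefficients in $\aff(T(B))$. By mollifying it and taking Riemann sums, we can approximate it in the $C^1$-norm by finite sums $\sum_j\eta_j\otimes x_j$, where $x_j\in\aff(T(B))$ and the $\eta_j$ are smooth real forms supported in a fixed compact subset of $X_1$. Each $x_j$ is given by a self-adjoint element of $B$ \cite[Proposition 2.1]{CGSTW}, so such a sum comes from a form with self-adjoint coefficients in $\jj_1$. On the fixed compact set, fullness gives a positive lower bound for $m_\tau(\lambda,1)$ that is uniform in $\tau\in T(B)$. A close enough approximation therefore satisfies \eqref{eqn:flux} with the constant $K+2$.
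\end{proof}

\begin{thebibliography}{99}

\bibitem{AEL} Q.~An, G.~A.~Elliott and Z.~Liu, \emph{Classification of homomorphisms from $C(\Omega)$ to a $\cs$-algebra}, arXiv:2408.16657.

\bibitem{BDM} R.~Bhatia, C.~Davis and A.~McIntosh, \emph{Perturbation of spectral subspaces and solution of linear operator equations}, Linear Algebra Appl. \textbf{52/53} (1983), 45--67.

\bibitem{BK} E.~Blanchard and E.~Kirchberg, \emph{Non-simple purely infinite $\cs$-algebras: the Hausdorff case}, J. Funct. Anal. \textbf{207} (2004), 461--513.

\bibitem{Bost} J.-B.~Bost, \emph{Principe d'Oka, $K$-th\'eorie et syst\`emes dynamiques non commutatifs}, Invent. Math. \textbf{101} (1990), 261--333.

\bibitem{Cantier} L.~Cantier, \emph{Towards a classification of unitary elements of $\cs$-algebras}, arXiv:2304.01761.

\bibitem{CGSTW} J.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis and S.~White, \emph{Classifying $^*$-homomorphisms I: Unital simple nuclear $\cs$-algebras}, arXiv:2307.06480.

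\bibitem{CE} A.~Ciuperca and G.~A.~Elliott, \emph{A remark on invariants for $\cs$-algebras of stable rank one}, Int. Math. Res. Not. IMRN (2008), rnm158.

\bibitem{CZ} F.~Combes and H.~Zettl, \emph{Order structures, traces and weights on Morita equivalent $\cs$-algebras}, Math. Ann. \textbf{265} (1983), 67--81.

\bibitem{DE} M.~Dadarlat and S.~Eilers, \emph{On the classification of nuclear $\cs$-algebras}, Proc. London Math. Soc. \textbf{85} (2002), 168--210.

\bibitem{Davidson84} K.~R.~Davidson, \emph{The distance between unitary orbits of normal elements in the Calkin algebra}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{99} (1984), 35--43.

\bibitem{Davidson86} K.~R.~Davidson, \emph{The distance between unitary orbits of normal operators}, Acta Sci. Math. (Szeged) \textbf{50} (1986), 213--223.

\bibitem{EL} G.~A.~Elliott and Z.~Liu, \emph{Distance between unitary orbits in $\cs$-algebras with stable rank one and real rank zero}, J. Operator Theory \textbf{86} (2021), 299--316.

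\bibitem{ERS} G.~A.~Elliott, L.~Robert and L.~Santiago, \emph{The cone of lower semicontinuous traces on a $\cs$-algebra}, Amer. J. Math. \textbf{133} (2011), 969--1005.

\bibitem{Gabe} J.~Gabe, \emph{Classification of $\mathcal{O}_\infty$-stable $\cs$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024).

\bibitem{GM} J.~Gabe and A.~Miller, \emph{$\mathrm{K}_1^\Delta$ for $\cs$-algebras}, arXiv:2610.06187.

\bibitem{GongLin} G.~Gong and H.~Lin, \emph{Almost multiplicative morphisms and $K$-theory}, Internat. J. Math. \textbf{11} (2000), 983--1000.

\bibitem{Haagerup} U.~Haagerup, \emph{Quasitraces on exact $\cs$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014), 67--92.

\bibitem{dlHS} P.~de~la~Harpe and G.~Skandalis, \emph{D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach}, Ann. Inst. Fourier \textbf{34} (1984), 241--260.

\bibitem{Holbrook} J.~A.~Holbrook, \emph{Spectral variation of normal matrices}, Linear Algebra Appl. \textbf{174} (1992), 131--144.

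\bibitem{HuLin} S.~Hu and H.~Lin, \emph{Distance between unitary orbits of normal elements in simple $\cs$-algebras of real rank zero}, J. Funct. Anal. \textbf{269} (2015), 355--437.

\bibitem{JacelonMetrics} B.~Jacelon, \emph{Metrics on trace spaces}, arXiv:2112.03182.

\bibitem{JacelonLyre} B.~Jacelon, \emph{Tracially lyriform $\cs$-algebras}, arXiv:2511.15596.

\bibitem{JacelonHW} B.~Jacelon, \emph{A $\cs$-algebraic Hoffman--Wielandt theorem}, arXiv:2605.22585.

\bibitem{JST} B.~Jacelon, K.~R.~Strung and A.~S.~Toms, \emph{Unitary orbits of self-adjoint operators in simple $\js$-stable $\cs$-algebras}, J. Funct. Anal. \textbf{269} (2015), 3304--3315.

\bibitem{JSV} B.~Jacelon, K.~R.~Strung and A.~Vignati, \emph{Optimal transport and unitary orbits in $\cs$-algebras}, J. Funct. Anal. \textbf{281} (2021), 109068.

\bibitem{Jiang} X.~Jiang, \emph{Nonstable $K$-theory for $\js$-stable $\cs$-algebras}, arXiv:math/9707228.

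\bibitem{Karoubi} M.~Karoubi, \emph{Homologie cyclique et $K$-th\'eorie}, Ast\'erisque \textbf{149} (1987).

\bibitem{Lazar} A.~J.~Lazar, \emph{Spaces of affine continuous functions on simplexes}, Trans. Amer. Math. Soc. \textbf{134} (1968), 503--525.

\bibitem{MP} R.~B.~Melrose and P.~Piazza, \emph{Families of Dirac operators, boundaries and the $b$-calculus}, J. Differential Geom. \textbf{46} (1997), 99--180.

\bibitem{Phillips} N.~C.~Phillips, \emph{Approximation by unitaries with finite spectrum in purely infinite $\cs$-algebras}, J. Funct. Anal. \textbf{120} (1994), 98--106.

\bibitem{RS} L.~Robert and L.~Santiago, \emph{Classification of $\cs$-homomorphisms from $C_0(0,1]$ to a $\cs$-algebra}, J. Funct. Anal. \textbf{258} (2010), 869--892.

\bibitem{RordamUHF} M.~R{\o}rdam, \emph{On the structure of simple $\cs$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992), 255--269.

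\bibitem{RordamZ} M.~R{\o}rdam, \emph{The stable and the real rank of $\js$-absorbing $\cs$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

\bibitem{Skoufranis} P.~Skoufranis, \emph{Closed unitary and similarity orbits of normal operators in purely infinite $\cs$-algebras}, J. Funct. Anal. \textbf{265} (2013), 474--506.

\bibitem{Strassen} V.~Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. \textbf{36} (1965), 423--439.

\bibitem{TW} A.~S.~Toms and W.~Winter, \emph{Strongly self-absorbing $\cs$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3999--4029.

\bibitem{Yu} G.~Yu, \emph{The Novikov conjecture for groups with finite asymptotic dimension}, Ann. of Math. \textbf{147} (1998), 325--355.

\end{thebibliography}

\end{document}
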